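\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools,hyperref}
\usepackage[margin=1.15in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\LL}{\mathcal L}
\newcommand{\EE}{\mathcal E}
\newcommand{\FF}{\mathcal F}
\newcommand{\HH}{\mathcal H}
\newcommand{\DD}{\mathcal D}
\newcommand{\NN}{\mathcal N}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\UU}{\mathcal U}
\newcommand{\bW}{\overline W}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\lin}{\mathrm{lin}}
\newcommand{\Err}{\mathrm{Err}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\dom}{\operatorname{dom}}

\begin{document}

\title[The Dirac operator on loop space]{The Dirac operator on loop space and the Witten genus}
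\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 58J26; Secondary 58B25, 58J20}
\keywords{String geometry, free loop space, Dirac operator, Witten genus, Gaussian measure, equivariant index}

\begin{abstract}
We construct a self-adjoint Dirac operator on the free loop space of any closed Riemannian String manifold of even dimension at least six. We prove that its $S^1$-equivariant index is the Witten genus.

The operator acts on square integrable sections of the spinor bundle over the whole loop space, for a rotation invariant measure of full support. Its symbol is Clifford multiplication for a Sobolev metric, and it has a term of order zero built from the rotation vector field.

We show that the operator is essentially self-adjoint and has compact resolvent on every weight space of the circle. Witten's fixed point formula thus becomes a theorem about a Fredholm index. The weak $L^2$-metric of the sigma model is not treated.
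\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article is concerned with the analytic side of \emph{String geometry}: the Dirac operator on the free loop space $\LL X$ of a closed manifold $X$, and its index.

The subject comes from the physics of supersymmetric strings. Killingback \cite{K87} observed that $\LL X$ has a Spin structure if $X$ is \emph{String}, that is, if $X$ is Spin and $\frac12p_1(X)=0$. Witten \cite{W88} postulated a Dirac operator on $\LL X$ which commutes with the rotation of loops. He applied the fixed point formula to it, as though $\LL X$ were compact, and arrived at the series
\begin{equation}\label{eq:witten}
\sum_{j\ge0}q^j\int_X\widehat A(X)\operatorname{ch}(\Theta_j),
\qquad
\sum_{j\ge 0}q^j\,\Theta_j=\bigotimes_{k\ge1}\operatorname{Sym}_{q^k}(T_\C X).
\end{equation}
Up to the normalizing factor $\prod_k(1-q^k)^{\dim X}$, this is the \emph{Witten genus}.

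The geometry underlying this picture is now well understood. For Spin structures and spinor bundles on loop space we refer to \cite{M92,KM13,KW20,L23}. Becker \cite{B16} describes geometric String structures by differential String classes and shows that these transgress to differential Spin classes on the loop bundle. In \cite[Sect.~5.5]{B16} he points to the problems that this geometry leaves open: to construct the operator, to establish the Fredholm property, and to prove Witten's conjecture on the index.

Several partial solutions are known. Taubes \cite{T89} replaces $\LL X$ by the normal bundle of the constant loops and obtains an operator with index \eqref{eq:witten}. Loops in flat space are treated by Jaffe, Lesniewski and Weitsman \cite{JLW87} and by Spera and Wurzbacher \cite{SW03}. Landweber \cite{L01} treats homogeneous spaces by representation theory. For general $X$, there is a stochastic approach due to Jones and L\'eandre \cite{JL97}, and Stacey \cite{S08} defines an equivariant Dirac operator on smooth sections; see also the notes of Melrose \cite{M20}. Takata \cite{T22} proves a $KK$-theoretic fixed point formula for loop spaces with Sobolev metrics and leaves its identification with the Witten genus open. To our knowledge, none of these works provides a self-adjoint operator with a Fredholm index on the loop space of a general String manifold.

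Here we provide such an operator. Let $X$ be a closed Riemannian String manifold of even dimension $n\ge6$. We construct a rotation invariant Sobolev metric and a rotation invariant measure $\mu$ on the loop space. On the Hilbert space $L^2(\LL X,\mu;S)$ of sections of the spinor bundle we define an odd operator $D$ of Dirac type: its commutator with a function is Clifford multiplication by the gradient. We put $D_f=D-if\,c(K^\flat)$, where $K^\flat$ is a one-form dual to the rotation field $K$ and $f$ is a function of the length of $K$. Our main result, Theorem~\ref{thm:main}, says the following.
\begin{quote}
\emph{The operator $D_f$ is essentially self-adjoint for every $f$. If $f$ satisfies a growth condition, then $D_f$ has compact resolvent on every weight space of the circle, and its equivariant index is the series \eqref{eq:witten}.}
\end{quote}
There is no hypothesis on the curvature, the symmetries or the fundamental group of $X$.

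Since Witten's operator has no agreed definition, we point out the choices made. Our metric is of Sobolev class $H^r$, for any even $r\ge4$. It is not the $L^2$-metric, and we do not construct the supercharge of the quantized sigma model. Witten's term $c(K)$ is replaced by terms of the same kind for other invariant inner products. As on noncompact manifolds of finite dimension \cite{B02}, such a term has to grow at infinity, and the index does not depend on how it grows. We make no claim about the relation to Ricci curvature proposed in \cite{S96}.

The main tool is a system of \emph{Gaussian coordinates}. As in the Cartan development, we describe a loop by its velocity in a parallel frame. After a gauge fixing, the high Fourier modes of a derivative of the velocity become coordinates in which the measure is Gaussian. The curvature of $X$ acts on these coordinates by rotations. Such rotations are a familiar difficulty in stochastic analysis on path spaces \cite{D92}, and they are not small perturbations. Our gauge confines them to a finite dimensional group $\mathrm U(n)$. On a principal $\mathrm U(n)$-bundle the operator then consists of free field operators and finitely many ordinary derivatives. This makes classical methods available: Friedrichs mollifiers, a Weitzenb\"ock formula, Kohn's subelliptic estimate \cite{K73}, and excision as in the relative index theorem \cite{GL83}. The Weitzenb\"ock formula controls only half of the derivatives. The generator of rotations controls the other half, and the same estimate forces low energy sections towards the constant loops.

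In Section~\ref{sec:geometry} we construct the metric, the coordinates and the measure. Section~\ref{sec:dirac} introduces the operator and proves self-adjointness. Section~\ref{sec:fredholm} establishes the Fredholm property, and Section~\ref{sec:index} computes the index. The appendix supplies the form of the spinor bundle that we need.

\section{Geometry of the free loop space}\label{sec:geometry}

Throughout, $X$ is a closed Riemannian String manifold of even dimension $n\ge6$, isometrically embedded in a Euclidean space. We fix an even integer $r\ge4$. Let $S^1=\R/2\pi\Z$, with measure $dt/2\pi$, and let $\LL X$ be the Hilbert manifold $H^1(S^1,X)$.

The circle acts continuously on $\LL X$ by the diffeomorphisms $\gamma\mapsto\gamma(\cdot+\varphi)$. The word \emph{invariant} refers to this action. Its generator $K(\gamma)=\dot\gamma$ is defined on $H^2$-loops. There are smooth invariant partitions of unity, built from the bump functions $\gamma\mapsto\int\chi(\|\gamma-\gamma_0(\cdot+\varphi)\|^2_{H^1})\,d\varphi$.

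\subsection{A connection adapted to the spectrum}

Let $\EE_\gamma$ be the space of $L^2$-sections of $\gamma^*TX$. On its complexification we have the self-adjoint operator $A=-i\nabla_t$. Let $\EE^s$ be the Sobolev spaces with norms $\|x\|_s=\|(1+A^2)^{s/2}x\|$, so that $T\LL X=\EE^1$.

Near any loop, a parallel frame and a smooth logarithm of the holonomy give a unitary $H^1$-frame of $\gamma^*T_\C X$ which is smooth in $\gamma$. In this frame $A$ acts on the $k$-th Fourier coefficient as $k+a(\gamma)$, with a Hermitian matrix $a(\gamma)$. Hence the $\EE^s$ are smooth bundles, and the functions of $A$ used below are smooth in $\gamma$. Eigensections have constant length. The spectrum is symmetric and $1$-periodic, with at most $n$ points in each period. The analogous statements hold for sections of $\gamma^*\mathfrak{so}(TX)$.

Put $\delta=1/4n$. Choose an even function $\psi_0\in C_c^\infty(-\delta,\delta)$ which equals $1$ near $0$. Let $\nabla^0$ be the pointwise Levi-Civita connection on $\EE$, and let $R^X$ be the curvature tensor of $X$. We define an invariant metric connection on $\EE$ by
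\[
\nabla_Y=\nabla^0_Y+\xi(Y),\qquad \xi(Y)=\nabla_t^{-1}\big(1-\psi_0(A)\big)R^X(Y,\dot\gamma).
\]

\begin{lem}\label{lem:connection}
The connection $\nabla$ commutes with multiplication by $e^{it}$. It preserves the spectral subbundle of $A$ for any interval whose end points have distance greater than $\delta$ from the spectrum. The infinitesimal rotation of sections of $\EE$ is $\nabla_K-\nabla_t$. Moreover, $[\nabla_Y,\nabla_t]$ is a pointwise endomorphism, and uniformly in $\gamma$ we have
\begin{equation}\label{eq:xi}
\|\xi(Y)\|_{L^\infty}+\|[\nabla_Y,\nabla_t]\|_{L^\infty}\le C\|\dot\gamma\|_0\|Y\|_0 .
\end{equation}
\end{lem}

\begin{proof}
The first claim is clear. From $[\nabla^0_Y,\nabla_t]=R^X(Y,\dot\gamma)$ we get
\[
[\nabla_Y,\nabla_t]=\psi_0(A)R^X(Y,\dot\gamma).
\]
The right hand side is a sum of eigensections with eigenvalues in $(-\delta,\delta)$. It shifts eigenvalues of $A$ by less than $\delta$, so it commutes with the spectral projection $\Pi$ in question. Differentiating $[\Pi,A]=0$, we see that $\nabla_Y\Pi$ commutes with $A$, hence with $\Pi$. The derivative of a projection is off-diagonal, so $\nabla_Y\Pi=0$.

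The infinitesimal rotation is $\nabla^0_K-\nabla_t$, and $\xi(K)=0$. Finally, expansion in eigensections gives uniform bounds for $\psi_0(A):L^1\to L^\infty$ and for $\nabla_t^{-1}(1-\psi_0(A)):L^1\to L^2$. The latter operator is then uniformly bounded into $W^{1,1}\subset L^\infty$. This proves \eqref{eq:xi}.
\end{proof}

Each period contains a point at distance greater than $\delta$ from the spectrum. Thus $\EE_\C$ is locally a sum of parallel subbundles belonging to spectral intervals of length one. In particular, $\nabla$ extends to all $\EE^s$, and the bound \eqref{eq:xi} for $[\nabla_Y,\nabla_t]$ holds for its operator norm on each of them.

\subsection{The Riemannian metric}

Choose smooth even functions $\psi_1,\psi_2$ on $\R$. We require that $\psi_1=0$ on $[-1,1]$, that $\psi_2>0$, and that $\psi_1(x)=1$ and $\psi_2(x)=x^r$ for $|x|\ge2$. Put $m=m_0(1+\|\dot\gamma\|_0^2)$, with a constant $m_0\ge2$ to be fixed shortly. We define
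\begin{align*}
\kappa Y&=\psi_1(A/m)\,\nabla_t^{-r-1}\big(\nabla_Y\nabla_t^r\dot\gamma-\nabla_t^{r+1}Y\big),\\
e(Y)&=m^r\psi_2(A/m)\,(Y+\kappa Y),\qquad g(Y,Y)=\|e(Y)\|_0^2 .
\end{align*}
We will also use the invariant function and the invariant one-form
\[
\sigma(\gamma)=\|\dot\gamma\|_1^2\in[0,\infty],\qquad K^\flat(Y)=\langle\dot\gamma,Y\rangle_1 .
\]
They satisfy $K^\flat(K)=\sigma$. The sets $\{\sigma\le R\}$ are closed in $\LL X$ and bounded in $H^2$. Hence they are compact.

\begin{lem}\label{lem:metric}
If $m_0$ is large enough, then $1+\kappa$ is a smooth automorphism of $T\LL X$. For $\gamma\in H^r(S^1,X)$, the map $e:\EE^r_\gamma\to\EE_\gamma$ is an isomorphism, and
\begin{equation}\label{eq:complete}
|d\sigma|_g\le C(1+\sigma).
\end{equation}
\end{lem}

\begin{proof}
Since $\nabla^0_Y\dot\gamma=\nabla_tY$, the bracket in the definition of $\kappa$ equals $\nabla_t^r(\xi(Y)\dot\gamma)+[\nabla_Y,\nabla_t^r]\dot\gamma$. We have $\|\nabla_t\xi(Y)\|_0\le C\|\dot\gamma\|_0\|Y\|_1$. Together with \eqref{eq:xi} this yields
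\[
m\|\kappa Y\|_0\le\|\kappa Y\|_1\le C\|\dot\gamma\|_0^2\|Y\|_0,\qquad
\|\kappa Y\|_2\le C\|\dot\gamma\|_0\|\dot\gamma\|_1\|Y\|_1,
\]
with $C$ independent of $m_0$. Fix $m_0\ge2C$. Then $\kappa$ has norm at most $\frac12$ on $\EE^0$. If $\gamma\in H^p$ for an integer $p\ge1$, then $\kappa$ maps $\EE^s$ to $\EE^{s+1}$ for $s=0,\dots,p-1$. Hence $1+\kappa$ is invertible on $\EE^p$. This proves the first two claims.

Now let $g(Y,Y)=1$. Then $\|Y+\kappa Y\|_s\le Cm^{s-r}$ for $s=0,1,2$. We obtain in turn $\|Y\|_0\le Cm^{-r}$, $\|Y\|_1\le Cm^{1-r}$ and $\|Y\|_2\le C(1+\sqrt\sigma)$. Inserting these bounds into
\[
\tfrac12d\sigma(Y)=\langle\nabla_tY,\dot\gamma\rangle+\langle\nabla_t^2Y+R^X(Y,\dot\gamma)\dot\gamma,\nabla_t\dot\gamma\rangle
\]
gives \eqref{eq:complete}.
\end{proof}

Thus $g$ is an invariant strong Riemannian metric on $H^r(S^1,X)$. It agrees with $\|\nabla_t^rY\|_0^2$ up to terms of lower order.

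\subsection{Gaussian coordinates}

We call $\lambda\in\R$ a \emph{cut} at $\gamma$ if $\lambda>2m(\gamma)$ and $\lambda$ has distance greater than $\delta$ from the spectrum of $A$. The loops at which $\lambda$ is a cut form an invariant open set $\UU_\lambda$. These sets cover $\LL X$. Over $\UU_\lambda$ we have a parallel splitting
\[
\EE_\C=E^\lambda_\C\oplus N^\lambda\oplus\overline{N^\lambda}.
\]
Here the real bundle $E^\lambda$ belongs to the interval $(-\lambda,\lambda)$, and $N^\lambda$ belongs to $(\lambda,\infty)$. Put $\ell=\lfloor\lambda\rfloor$. Let $B^\lambda$ be the spectral subbundle for $(\lambda-\ell-1,\lambda-\ell)$. It has rank $n$, and $N^\lambda=\bigoplus_{k>\ell}e^{ikt}B^\lambda$.

Let $\FF^\lambda\to\UU_\lambda$ be the bundle of unitary frames $(v_1,\dots,v_n)$ of $B^\lambda$. The circle acts on it. Let $\omega$ be the connection form of $\nabla$. For $I=(k,i)$ with $k>\ell$ and $1\le i\le n$, we write $|I|=k$ and $v_I=e^{ikt}v_i$. In the basis $(v_I)$ of $N^\lambda$ we have $A=k+a$, where $a$ is a smooth Hermitian $n\times n$ matrix with $\|a\|<1$. Matrices of size $n$ act in the same way for every $k$.

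Let $z_I$ be the coefficient of $v_I$ in $-iA^r\dot\gamma$. This defines a smooth map
\[
z:\FF^\lambda\to Z=\Big\{(z_I)\;\Big|\;\sum|I|^{-2r}|z_I|^2<\infty\Big\}.
\]
Rotation by $\varphi$ multiplies $z_I$ by $e^{i|I|\varphi}$. The correction $\kappa$ was chosen so that
\begin{equation}\label{eq:coframe}
\text{the $N^\lambda$-component of $e$ is }A^{-1}(dz+\omega z).
\end{equation}
Denote the $E^\lambda$-component of $e$ by $\vartheta$. By Lemma~\ref{lem:metric}, the map
\begin{equation}\label{eq:parallelism}
(\vartheta,\omega,dz):T\FF^\lambda\to E^\lambda\oplus\mathfrak u(n)\oplus Z
\end{equation}
is an isomorphism. Hence $z$ is a submersion with finite dimensional fibers. By a \emph{chart} we mean local coordinates $(y,z)\in\R^d\times Z$ on $\FF^\lambda$. We write $\partial_I=\partial/\partial z_I$ and $\bar\partial_I=\partial/\partial\bar z_I$. With $z_k=(z_{(k,i)})_i\in\C^n$ we have
\begin{equation}\label{eq:sigma}
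\sigma=(\text{smooth function})+2\sum_{k>\ell}\big|(1+(k+a)^2)^{1/2}(k+a)^{-r}z_k\big|^2 .
\end{equation}
Thus $\sigma$ is finite precisely when $z$ lies in the Hilbert space $Z_1=\{\sum|I|^{2-2r}|z_I|^2<\infty\}$.

\begin{defn}
A subset of $\LL X$ or $\FF^\lambda$ is \emph{tight} if it is compact and $\sigma$ is bounded on it. A Banach space valued function is \emph{regular} if, in charts, it is smooth on $\R^d\times Z_1$ and each of its derivatives is bounded on tight sets. For a family of regular functions we write $b_I=O(|I|^{-p})$ if these bounds hold for $|I|^pb_I$ uniformly in $I$.
\end{defn}

Smooth functions on $\FF^\lambda$ are regular. So are $\sigma$, the one-form $K^\flat$, and the section $K$ of $\EE^1$. The $I$-th basis vector has norm $|I|^{1-r}\le|I|^{-3}$ in $Z_1$. Therefore each derivative $\partial_I$ or $\bar\partial_I$ of a regular function gains a factor $|I|^{-3}$.

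Let $(e_i)$ be a local orthonormal frame of $E^\lambda$. We denote the vector fields dual to \eqref{eq:parallelism} by $V_i$, $U_\zeta$, $W_I$ and $\bW_I$. They correspond to $e_i$, to $\zeta\in\mathfrak u(n)$, to $\partial_I$ and to $\bar\partial_I$, respectively. The $V_i$ and $U_\zeta$ span the tangent spaces of the fibers of $z$. In a chart,
\begin{equation}\label{eq:W}
W_I=\partial_I+\sum_{i=1}^d\eta^i_I\,\partial_{y_i},\qquad\eta^i_I=O(|I|^{-3}).
\end{equation}
Consequently, \emph{the bracket of any two of the fields $V_i,W_I,\bW_I$ is a combination of the $V_i$ and $U_\zeta$, and each index $I$ contributes a factor $O(|I|^{-3})$ to the coefficients.} The generator of rotations on $\FF^\lambda$ is
\begin{equation}\label{eq:K}
\widetilde K=i\sum_I|I|\,(z_IW_I-\bar z_I\bW_I)+\sum_i\vartheta^i(K)V_i+U_{\omega(\widetilde K)} .
\end{equation}
The coefficients $\vartheta(K)$ and $\omega(\widetilde K)=ia$ are regular.

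\subsection{The measure}

Let $\Gamma$ be the product of the probability measures $\pi^{-1}e^{-|z_I|^2}d^2z_I$. Given a submersion onto an open subset of $Z$ with finite dimensional fibers, we call a measure on its domain \emph{Gaussian} if in charts it has the form $\varrho\,dy\,d\Gamma$, with $\varrho$ smooth and positive. By the change of variables formula in the fibers, this notion does not depend on the choice of $y$.

The coframe $(\vartheta,\omega)$ defines a volume density on the fibers of $z$. Integrating it against $\Gamma$, we obtain a Gaussian measure on $\FF^\lambda$ which is preserved by $\mathrm U(n)$ and by the circle. Let $\mu^\lambda$ be its image on $\UU_\lambda$.

\begin{lem}
On $\UU_\lambda\cap\UU_{\lambda'}$, the measures $\mu^\lambda$ and $\mu^{\lambda'}$ differ by a smooth positive factor.
\end{lem}

\begin{proof}
After exchanging $\lambda$ and $\lambda'$ if necessary, we have parallel splittings $B^\lambda=B_1\oplus B_2$ and $B^{\lambda'}=e^{it}B_1\oplus B_2$. The bundle $\FF'$ of adapted frames is a reduction of both $\FF^\lambda$ and $\FF^{\lambda'}$, compatible with the connections. By \eqref{eq:coframe}, both $z$ and $z'$ are submersions on $\FF'$. They differ by relabelling the coordinates and omitting finitely many of them. Hence they define the same Gaussian measures on $\FF'$. Let $\mu'$ be one of these.

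The map $\FF'\times\mathrm U(n)\to\FF^\lambda$, $(v,u)\mapsto vu$, is a fiber bundle with compact fiber. It pulls $z$ back to $u^{-1}z$. Since $\mathrm U(n)$ preserves $\Gamma$, the product of $\mu'$ with Haar measure is Gaussian for the submersion $u^{-1}z$. Its image on $\FF^\lambda$ is therefore Gaussian. Thus the image of $\mu'$ on $\LL X$ is a smooth positive multiple of $\mu^\lambda$. The same holds for $\lambda'$.
\end{proof}

We patch the $\mu^\lambda$ with an invariant partition of unity. The result is an invariant Radon measure $\mu$ on $\LL X$ of full support. It is carried by $H^r(S^1,X)$, since $\sum|I|^{-2}|z_I|^2$ is finite almost surely. On $\FF^\lambda$ we use from now on the $\mathrm U(n)$-invariant lift of $\mu$. Integration by parts in a chart gives the formal adjoints
\begin{equation}\label{eq:adjoint}
\bW_I^*=-W_I+\bar z_I+\tau_I,\qquad W_I^*=-\bW_I+z_I+\bar\tau_I,\qquad\tau_I=O(|I|^{-3}).
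\end{equation}
The operator $V_i+V_i^*$ is multiplication by a smooth function.

\section{The Dirac operator}\label{sec:dirac}

In this section we define the Dirac operator and prove that it is essentially self-adjoint. Clifford multiplication is complex linear, with $c(x)^2=-\|x\|_0^2$ for real $x$ and $c(x)^*=-c(\bar x)$.

\subsection{The spinor bundle}

We describe the spinor bundle by spectral cuts, in the manner of \cite{CMM97}. The following proposition is the only place where the String condition is used. It is proved in Appendix~\ref{app:spinors}.

\begin{prop}[Spinor bundle]\label{prop:spinors}
There is a continuous equivariant bundle $S=S^+\oplus S^-$ of Hilbert spaces over $\LL X$, with equivariant Clifford multiplication by $\EE$, such that the following holds.
\begin{enumerate}
\item[(i)] Over $\UU_\lambda$, the vectors annihilated by $c(\overline{N^\lambda})$ form a bundle $S^\lambda$ of irreducible graded modules for the Clifford algebra of $E^\lambda$. We have $S=S^\lambda\,\widehat\otimes\bigwedge N^\lambda$.
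\item[(ii)] The $S^\lambda$ are smooth bundles with invariant unitary connections, compatible with $\nabla$ and with Clifford multiplication. For $\lambda<\lambda'$, the inclusion $S^\lambda\subset S^{\lambda'}$ is smooth and parallel. The infinitesimal rotation of sections of $S^\lambda$ differs from $\nabla_K$ by a smooth endomorphism.
\item[(iii)] Over the constant loops, $S=S_X\,\widehat\otimes\bigwedge\big(\bigoplus_{k>0}e^{ikt}T_\C X\big)$. Here $S_X$ is the spinor bundle of $X$, with the trivial action of the circle.
\end{enumerate}
\end{prop}

Put $\HH=L^2(\LL X,\mu;S)$. The circle acts on $\HH$ by pull-back. We write this action as $e^{i\varphi P}$, and we put $\HH_j=\ker(P-j)$.

Let $\DD\subset\HH$ be the span of the sections $\chi(\sigma)s$, where $\chi\in C_c^\infty(\R)$ and where $s$ is, near each loop, a smooth section of some $S^\lambda$. The space $\DD$ is dense and invariant. It is preserved by multiplication with smooth functions on $\LL X$ and with smooth functions of $\sigma$.

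Over $\UU_\lambda$, we regard sections of $S$ as $\mathrm U(n)$-equivariant sections of $S^\lambda\,\widehat\otimes\bigwedge\ell^2$ on $\FF^\lambda$, where $\ell^2$ has the basis $(v_I)$. Elements of $\DD$ are regular, and locally they involve only finitely many $v_I$. The operators $c_I=c(v_I)$ are constant and satisfy $c_Ic_J^*+c_J^*c_I=2\delta_{IJ}$. In a local trivialization of $S^\lambda$ we have
\begin{equation}\label{eq:P}
P=-i\widetilde K-\tfrac12\sum_I|I|\,c_Ic_I^*+(\text{regular endomorphism of }S^\lambda).
\end{equation}

\subsection{Definition of the operator}

Choose a smooth real function $h$ with $h(x)+h(-x)=1$ and $h(x)=1$ for $x\ge1$. For $s\in\DD$ and a $g$-orthonormal basis $(Y_l)$ put
\[
\mathsf d\,s=\sum_l c\big(h(A)e(Y_l)\big)\nabla_{Y_l}s .
\]
This contraction is well defined and independent of the basis, because the inclusion $\EE^r\subset\EE^2$ is of trace class. By \eqref{eq:coframe}, on $\FF^\lambda$ it reads
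\begin{equation}\label{eq:d}
\mathsf d=\sum_ic(h(A)e_i)\nabla_{V_i}+\sum_{I,J}A_{IJ}\,c_I\nabla_{\bW_J},
\end{equation}
where $(A_{IJ})$ is the block diagonal matrix with blocks $k+a$. By \eqref{eq:adjoint}, the formal adjoint $\mathsf d^*$ is defined on $\DD$, where it is locally a finite sum. For a one-form $\beta$ with $g$-dual vector $\beta^\sharp$ we write $c(\beta)=c(e(\beta^\sharp))$.

\begin{defn}
The \emph{Dirac operator} on $\LL X$ is $D=\mathsf d+\mathsf d^*$, with domain $\DD$. For a smooth function $f:[0,\infty)\to\R$ we put
\[
D_f=D-if(\sigma)\,c(K^\flat).
\]
\end{defn}

These operators are symmetric and odd, and they commute with the circle. Since $h(x)+h(-x)=1$, they are of Dirac type:
\[
[D_f,\phi]=c(d\phi)
\]
for smooth functions $\phi$ on $\LL X$ and for smooth functions of $\sigma$. For the same reason, $D_f$ is obtained from $D$ by replacing $\nabla$ with $\nabla-if(\sigma)K^\flat$.

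\begin{rem}
The following formal comparison is not used in the proofs. If one conjugates away the Gaussian weight, then $D$ becomes $\sum c(e(Y_l))\nabla_{Y_l}$ plus a term of order zero. The leading part of that term is Clifford multiplication by $-\frac i2\langle|A|^{2r+1}K,\cdot\,\rangle$. Thus $D$ has the shape of Witten's deformed Dirac operator.
\end{rem}

\subsection{Self-adjointness}

\begin{lem}\label{lem:friedrichs}
Let $s\in\dom(D^*)$ have tight support. Then there are $s_l\in\DD$, supported in a fixed tight set, such that $s_l\to s$ and $Ds_l\to D^*s$.
\end{lem}

\begin{proof}
Formula \eqref{eq:d} defines $D$ on all sections over $\FF^\lambda$, equivariant or not, and it commutes with averaging over $\mathrm U(n)$. Using partitions of unity, it thus suffices to approximate a section $s$ with tight support in one chart. Choose a cut-off $\chi_0=\chi(\sigma)\phi$ with $\chi_0s=s$, where $\chi\in C_c^\infty(\R)$ and $\phi$ is smooth and supported in the chart. We trivialize $S^\lambda$ and conjugate by $\varrho^{1/2}$. Then $\widetilde D=\chi_0D\chi_0$ is an operator on $\R^d\times Z$ with the measure $dy\,d\Gamma$.

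Consider the self-adjoint operator
\[
\mathsf H=1-\Delta_y+\sum_I|I|^2\big(\partial_I^*\partial_I+\bar\partial_I^*\bar\partial_I+\tfrac12c_Ic_I^*\big).
\]
Let $\|\cdot\|_{\mathsf H}$ be the norm of its form domain. A form core consists of the polynomials in finitely many $z_I,\bar z_I,v_I$ with coefficients in $C_c^\infty(\R^d)$.

By \eqref{eq:W} and \eqref{eq:d}, the operator $\chi_0\mathsf d\chi_0$ is a \emph{finite} sum of products $F\mathsf T$. Here $\mathsf T$ is one of
\[
1,\qquad\partial_{y_i},\qquad\sum_I|I|\,c_I\bar\partial_I,\qquad\sum_kc_{(k,i)}\bar\partial_{(k,i')} .
\]
The factor $F$ has the form $b+\sum b_Ic_I$, where $b$ and $b_I=O(|I|^{-2})$ are regular matrix functions supported in a fixed tight set. By the commutation relations, $\mathsf T$ and $\mathsf T^*$ commute with $\mathsf H$ and are bounded by a multiple of $\mathsf H^{1/2}$. The functions $F$ and $\partial_{y_i}F$ are bounded, and so are
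\[
\sum_I|I|^2|b_I|^2\qquad\text{and}\qquad\sum_I|I|^2\big(|\partial_IF|^2+|\bar\partial_IF|^2\big).
\]
Hence $F$ and $F^*$ preserve the form domain. The Leibniz rule and $[\mathsf H,c_I]=|I|^2c_I$ give, in the sense of forms,
\[
|\langle[\mathsf H,F]s',s''\rangle|\le C\big(\|s'\|_{\mathsf H}\|s''\|+\|s'\|\,\|s''\|_{\mathsf H}\big).
\]
Put $\mathsf J_l=(1+\mathsf H/l)^{-1}$. It follows that
\[
[F\mathsf T,\mathsf J_l]=l^{-1}\,\mathsf J_l\,[\mathsf H,F]\,\mathsf J_l\,\mathsf T
\]
is bounded on $L^2$, uniformly in $l$. Taking adjoints, we find that $[\widetilde D,\mathsf J_l]$ is uniformly bounded.

The operator $\widetilde D$ is bounded from the form domain to $L^2$. By duality it maps $L^2$ to the dual of the form domain. By hypothesis $\widetilde Ds\in L^2$. Hence $\widetilde D\mathsf J_ls=\mathsf J_l\widetilde Ds+[\widetilde D,\mathsf J_l]s$ is bounded in $L^2$, and it converges weakly to $\widetilde Ds$. A closed subspace is weakly closed, so $s$ is a limit of polynomials $s'_l$ in the graph norm of $\widetilde D$. The sections $s_l=\chi_0^2s_l'$ have the required properties.
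\end{proof}

\begin{thm}[Self-adjointness]\label{thm:sa}
For every $f$, the operator $D_f$ is essentially self-adjoint on $\DD$.
\end{thm}

\begin{proof}
Let $s\in\dom(D_f^*)$, and let $\chi\in C_c^\infty(\R)$ equal $1$ near $0$. By \eqref{eq:complete}, the gradients of the functions $\chi_l=\chi(l^{-1}\log(1+\sigma))$ tend to zero uniformly. Hence $\chi_ls\to s$ in the graph norm. Each $\chi_ls$ has tight support, and $D_f-D$ is bounded on tight sets. Now apply Lemma~\ref{lem:friedrichs}.
\end{proof}

We denote the closure by $D_f$ as well. Let $\DD_j$ be the projection of $\DD$ to $\HH_j$. It is a core for $D_f$ on $\HH_j$. The projection is an integral over the circle. Its Riemann sums lie in $\DD$, have uniformly tight support, and converge in the graph norms of $D_f$ and $P$. Estimates in these norms therefore pass from $\DD$ to $\DD_j$.

\section{The Fredholm property}\label{sec:fredholm}

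In this section we show that $D_f$ has compact resolvent on each $\HH_j$ if $f$ is suitably large.

We begin locally. Fix a tight set $\mathcal K\subset\UU_\lambda$. Suppose that $E^\lambda$ and $S^\lambda$ are trivialized near $\mathcal K$ in such a way that the $c(e_i)$ are constant. Let $s\in\DD$ be supported in $\mathcal K$. Vector fields on $\FF^\lambda$ act on sections through the connection $d-if(\sigma)K^\flat$. Then \eqref{eq:adjoint} remains valid. The commutator of two vector fields acquires a scalar curvature term. Put
\[
[f]=\sup_{\operatorname{supp}s}\big(|f(\sigma)|+|f'(\sigma)|\big).
\]
For the fields $V_i,W_I,\bW_I$, the curvature term is bounded by $C[f]$, with a factor $|I|^{-3}$ for each index $I$.

For a large parameter $M$ we put $w_I=\min(|I|^2,M|I|)$ and
\[
\QQ_0(s)=\sum_i\|V_is\|^2+\sum_I|I|^2\big(\|\bW_Is\|^2+\|c_I^*s\|^2\big),\qquad
\QQ(s)=\QQ_0(s)+\sum_Iw_I\|W_Is\|^2 .
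\]
Constants $C$, and the lower bound for $M$, may depend on $\mathcal K$. They do not depend on $s$ or $f$, and $C$ does not depend on $M$.

\subsection{Rotations of the frame}

The operator $D_f$ contains no derivative in the directions $U_\zeta$, but such derivatives occur in its square. We control them by equivariance and by the identity
\begin{equation}\label{eq:normal}
z_JW_I-\bar z_I\bW_J=W_J^*W_I-\bW_I^*\bW_J+[\bW_J,W_I]-\bar\tau_JW_I+\tau_I\bW_J ,
\end{equation}
which is immediate from \eqref{eq:adjoint}.

\begin{lem}\label{lem:U}
Fix $\zeta\in\mathfrak u(n)$ and a regular function $b$ with values in the bounded operators on the fiber. Let $s'$ be a regular section on $\FF^\lambda$ with tight support, not necessarily equivariant. For large $M$ we have
\[
|\langle b\,U_\zeta s,s'\rangle|\le C\,\QQ(s)^{1/2}\big(M^{-2}\QQ(s')^{1/2}+M^r\|s'\|\big)+CM^{-1}[f]\,\|s\|\,\|s'\| .
\]
\end{lem}

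\begin{proof}
The fundamental vector field of $\zeta$ has $\vartheta=0$, $\omega=\zeta$ and $dz=-\zeta z$. Equivariance of $s$ therefore gives
\[
U_\zeta s=\sum_{|I|=|J|}\zeta_{IJ}\big(z_JW_I-\bar z_I\bW_J\big)s-\tfrac12\sum_{|I|=|J|}\zeta_{IJ}\,c_Ic_J^*s .
\]
The series converge in $L^2$, since $W_Is$ and $\bW_Is$ are $O(|I|^{-3})$. The second sum has norm at most $C\sum\|c_J^*s\|\le C\QQ(s)^{1/2}$. Over $\mathcal K$ we have $\sum_{|I|\le M}|z_I|^2\le CM^{2r}$. Hence the part of the first sum with $|I|\le M$ has norm at most $CM^r\QQ(s)^{1/2}$.

To the part with $|I|>M$ we apply \eqref{eq:normal}. The terms containing $\tau$ have total norm at most $C\QQ(s)^{1/2}$. The commutators add up to a combination of the $V_i$ and $U_{\zeta'}$ with coefficients $O(M^{-5})$, plus a function bounded by $CM^{-5}[f]$. Let $\zeta$ run through a basis of $\mathfrak u(n)$, and move the terms $U_{\zeta'}s$ to the left. For large $M$ we can solve the resulting linear system for the $U_\zeta s$. This replaces $b$ by functions $b'$ which are regular uniformly in $M$.

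It remains to estimate the terms of second order. We have
\[
\langle b'W_J^*W_Is,s'\rangle=\langle W_Is,\;b'^*W_Js'+(W_Jb'^*)s'\rangle .
\]
Moreover, $w_I\ge M^2$ for $|I|>M$. So the sum of these terms is at most $C\QQ(s)^{1/2}(M^{-2}\QQ(s')^{1/2}+\|s'\|)$. The terms $\bW_I^*\bW_J$ are treated in the same way.
\end{proof}

\subsection{The main estimate}

\begin{prop}[Main estimate]\label{prop:estimate}
For all large $M$ we have
\begin{equation}\label{eq:main}
\tfrac12\QQ(s)+M\int f\,K^\flat(K)\,|s|^2\,d\mu\le C\|D_fs\|^2+M\langle Ps,s\rangle+C\big(M^{2r+2}+[f]\big)\|s\|^2 .
\end{equation}
\end{prop}

\begin{proof}
Put
\[
\Err=M^{-1}\QQ(s)+M^{r+1}\QQ(s)^{1/2}\|s\|+(M^3+[f])\|s\|^2 .
\]
By Lemma~\ref{lem:U}, for regular $b$ we have
\begin{equation}\label{eq:err}
M\big(|\langle bU_\zeta s,s\rangle|+|\langle bV_is,s\rangle|+|\langle bs,s\rangle|\big)\le C\,\Err .
\end{equation}

We first use a Weitzenb\"ock formula to estimate $\QQ_0(s)$. Let $\alpha$ run through the indices $i$, $I$ and $\bar I$. Put
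\[
c_i=c(e_i),\quad c_{\bar I}=-c_I^*,\qquad
L_i=\tfrac12(V_i-V_i^*),\quad L_I=\sum_JA_{IJ}\bW_J,\quad L_{\bar I}=-L_I^* .
\]
The $L_\alpha$ commute with the $c_\alpha$. The operator $D_f$ differs from $\sum c_\alpha L_\alpha$ by a bounded endomorphism which does not depend on $f$. Let $c_{\alpha\alpha'}=c_\alpha c_{\alpha'}$, except that $c_{ii}=0$ and $c_{\bar II}=-c_Ic_{\bar I}$. These operators are uniformly bounded and antisymmetric in the indices. The Clifford relations give
\begin{equation}\label{eq:weitzenbock}
\Big\|\sum_\alpha c_\alpha L_\alpha s\Big\|^2=\sum_i\|L_is\|^2+2\sum_I\|L_Is\|^2+\tfrac12\sum_{\alpha,\alpha'}\big\langle c_{\alpha\alpha'}[L_\alpha,L_{\alpha'}]s,s\big\rangle .
\end{equation}
This identity is algebraic if $|I|$ is bounded. It passes to the limit by the estimates below, which show that all sums converge absolutely.

By \eqref{eq:adjoint}, we have $[\bW_I,\bW_J^*]=\delta_{IJ}-[\bW_I,W_J]+\bW_I\tau_J$. The term $\delta_{IJ}$ contributes
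\[
\sum_{I,J}\langle(A^2)_{IJ}\,c_Ic_J^*s,s\rangle\ge\tfrac14\sum_I|I|^2\|c_I^*s\|^2
\]
to the last sum in \eqref{eq:weitzenbock}, because $k+a\ge k/2$. For the same reason $\sum\|L_Is\|^2\ge\frac14\sum|I|^2\|\bW_Is\|^2$.

The remaining terms of the commutators are of two kinds. Those of the first kind are combinations of $V_i$, $U_\zeta$, $1$ and the curvature term, with a factor $O(|I|^{-2})$ for each index $I$ or $\bar I$. We sum the coefficients and apply \eqref{eq:err}. Those of the second kind arise when $L_\alpha$ differentiates the matrix $a$. They have the form $b\bW_J$ or $\bW_J^*b$. Here $b=O(|I|^{-2})$ if $\alpha$ is $I$ or $\bar I$, and $b=O(1)$ if $\alpha=i$, uniformly in $J$. After moving $\bW_J^*$ to the other side, their total is at most
\[
C\|s\|\sum_J\|\bW_Js\|\le C\,\QQ(s)^{1/2}\|s\| .
\]
We conclude that
\begin{equation}\label{eq:right}
\QQ_0(s)\le C\|D_fs\|^2+C\,\Err .
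\end{equation}

Next we use the momentum $P$ to estimate the derivatives $W_Is$. Put $G_I=z_IW_I-\bar z_I\bW_I$. From \eqref{eq:normal}, \eqref{eq:err} and $w_I\le|I|^2$ we obtain
\[
\sum_Iw_I\big(\|W_Is\|^2-\|\bW_Is\|^2\big)\le\operatorname{Re}\sum_Iw_I\langle G_Is,s\rangle+C\,\Err .
\]
On the right we replace $w_I$ by $M|I|$. This affects only the terms with $|I|<M$, and it changes the sum by at most $CM^{r+1}\QQ(s)^{1/2}\|s\|$. By \eqref{eq:K} and \eqref{eq:P}, we have
\[
\sum_I|I|\,G_I=P-fK^\flat(K)+\tfrac12\sum_I|I|\,c_Ic_I^*
\]
up to a combination of $V_i$, $U_\zeta$ and $1$ with regular coefficients. The term containing $f$ appears because vector fields now act through $d-ifK^\flat$. Finally, $M\sum|I|\,\|c_I^*s\|^2\le\QQ_0(s)+CM^3\|s\|^2$. Using \eqref{eq:err} once more, we get
\[
\QQ(s)\le3\QQ_0(s)+M\big\langle(P-fK^\flat(K))s,s\big\rangle+C\,\Err .
\]
Now insert \eqref{eq:right}. For large $M$ we have $C\,\Err\le\frac12\QQ(s)+C'(M^{2r+2}+[f])\|s\|^2$, and \eqref{eq:main} follows.
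\end{proof}

\subsection{Local compactness}

\begin{prop}\label{prop:rellich}
For every $R$, the sections $s\in\DD$ which are supported in $\{\sigma\le R\}$ and satisfy $\|s\|+\|Ds\|+\|Ps\|\le1$ form a relatively compact subset of $\HH$.
\end{prop}

\begin{proof}
By a finite partition of unity we may assume that $s$ is supported in a set $\mathcal K$ as above. We take $f=0$ and fix $M$. Then \eqref{eq:main} shows that $\QQ(s)$ is bounded. Let $\phi$ be a smooth function supported in a chart. It suffices to show that the sections $s_1=\phi s$ form a relatively compact set in $L^2(dy\,d\Gamma)$.

We first gain half a derivative in $y$, by Kohn's argument. Choose a cut-off $\chi_0$ as in Lemma~\ref{lem:friedrichs}, equal to $1$ on the supports of all $s_1$. Put $\mathsf T_i=\chi_0\,\partial_{y_i}(1-\Delta_y)^{-1/2}\chi_0$. Then
\[
\|(1-\Delta_y)^{1/4}s_1\|^2\le\|s_1\|^2+\sum_i|\langle\partial_{y_i}s_1,\mathsf T_is_1\rangle| .
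\]
For fixed $z$, the operator $\mathsf T_i$ is pseudodifferential of order zero on $\R^d$, with bounds uniform in $z$. Its commutators with the $V_{i'}$ are therefore bounded. By \eqref{eq:W}, its commutators with $W_I$ and $\bW_I$ have norm at most $C|I|^{-3}$. Hence $\QQ(\mathsf T_is_1)$ is bounded. The field $\partial_{y_i}$ is a smooth combination of the $V_{i'}$ and $U_\zeta$. By Lemma~\ref{lem:U}, the right hand side above is bounded.

Let $\mathsf J$ be convolution in $y$ with a compactly supported mollifier. By what we have just shown, $\mathsf Js_1$ is uniformly close to $s_1$ if the mollifier is narrow enough. For fixed $\mathsf J$, formula \eqref{eq:W} gives
\[
\|\partial_I\mathsf Js_1\|\le\|W_Is_1\|+C_{\mathsf J}|I|^{-3},
\]
and likewise for $\bar\partial_I$. Since $w_I\ge|I|$, the sections $\mathsf Js_1$ are bounded in the form domain of
\[
-\Delta_y+\sum_I|I|\big(\partial_I^*\partial_I+\bar\partial_I^*\bar\partial_I+\tfrac12c_Ic_I^*\big).
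\]
Their supports in $y$ lie in a fixed ball. The sum over $I$ has the nonnegative integers as its only possible spectral values, each of finite multiplicity. By Rellich's theorem, the $\mathsf Js_1$ form a relatively compact set.
\end{proof}

\subsection{Behavior at infinity}

Put $\varepsilon=1/(4r+4)$. The freedom in the choice of $M$ yields a lower bound for $D_f^2$ which grows faster than linearly in $f$.

\begin{prop}\label{prop:infinity}
There is a continuous increasing function $C_*:[0,\infty)\to[1,\infty)$ with the following property. Suppose that $f>0$ satisfies
\begin{equation}\label{eq:admissible}
0\le f'\le f^{1+\varepsilon}\qquad\text{and}\qquad f^\varepsilon\ge C_*^2 .
\end{equation}
Then for all $j\in\Z$ and $s\in\dom(D_f)\cap\HH_j$ we have
\begin{equation}\label{eq:infinity}
\|D_fs\|^2\ge\int f^{1+\varepsilon}\Big(\frac{f^\varepsilon\,\sigma}{C_*}-C_*-|j|\Big)|s|^2\,d\mu ,
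\end{equation}
where $f$ and $C_*$ are evaluated at $\sigma$.
\end{prop}

\begin{proof}
If $\sum\phi_l^2=1$, then
\begin{equation}\label{eq:ims}
\sum_l\|D_f(\phi_ls)\|^2=\|D_fs\|^2+\sum_l\big\||d\phi_l|\,s\big\|^2,\qquad
\sum_l\langle P\phi_ls,\phi_ls\rangle=\langle Ps,s\rangle .
\end{equation}
We apply this to a finite partition of unity on $\{\sigma\le R\}$, and use \eqref{eq:main} and $K^\flat(K)\ge\sigma/2$. We obtain constants $C_R\ge1$, increasing in $R$, such that
\begin{equation}\label{eq:shell}
M\int\big(\tfrac12f\sigma-j\big)|s|^2\,d\mu\le C_R\|D_fs\|^2+C_R\big(M^{2r+2}+[f]\big)\|s\|^2
\end{equation}
for $M\ge C_R$ and all $s\in\DD_j$ supported in $\{\sigma\le R\}$.

Choose $\chi\in C_c^\infty(-1,1)$ with $\sum_{l\in\Z}\chi(x-l)^2=1$, and put $\chi_l=\chi(\sigma+\log f(\sigma)-l)$. On the support of $\chi_l$, the function $\sigma$ varies by at most $2$, and $f$ varies by at most a factor $e^2$. Let $f_l$ be the infimum of $f$ there, and let $R$ be the supremum of $\sigma$. For $s\in\DD_j$ we apply \eqref{eq:shell} to $\chi_ls$ with $M=f_l^{2\varepsilon}$. This is allowed if $C_*(\sigma)\ge C_{\sigma+2}$. Since $M^{2r+2}=f_l$ and $[f]\le Cf_l^{1+\varepsilon}$, we get
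\[
\|D_f(\chi_ls)\|^2\ge\int f^{1+\varepsilon}\Big(\frac{f^\varepsilon\sigma}{C\,C_{\sigma+2}}-C-|j|\Big)|\chi_ls|^2\,d\mu ,
\]
with $C$ independent of $l$ and $f$. By \eqref{eq:complete} and \eqref{eq:admissible}, we have $\sum|d\chi_l|^2\le C(1+\sigma)^2f^{2\varepsilon}$. We sum over $l$ and use \eqref{eq:ims}. This yields \eqref{eq:infinity} on $\DD_j$, for a suitable $C_*$. The weight in \eqref{eq:infinity} is bounded below, so the inequality extends to the domain by Fatou's lemma.
\end{proof}

\begin{defn}
We fix such a function $C_*$. Following the terminology of \cite{B02}, we call $f$ \emph{admissible} if it satisfies \eqref{eq:admissible}.
\end{defn}

In terms of $f^{-\varepsilon}$, the conditions read $-\varepsilon\le(f^{-\varepsilon})'\le0$ and $0<f^{-\varepsilon}\le C_*^{-2}$. So they are convex in $f^{-\varepsilon}$. They are satisfied by $f(x)^{-\varepsilon}=\int_x^\infty\eta$, for any smooth $\eta$ with $0\le\eta(x)\le\varepsilon e^{-x}C_*(x)^{-2}$ which is positive for large $x$. In particular, there are admissible functions which are constant near $0$. If $f$ is admissible and $T\ge1$, then $Tf$ is admissible.

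\begin{thm}[Fredholm property]\label{thm:fredholm}
If $f$ is admissible, then $D_f$ has compact resolvent on every $\HH_j$.
\end{thm}

\begin{proof}
For $\sigma\ge|j|+1$, the weight in \eqref{eq:infinity} is at least $\sigma-1-|j|$. Hence $\int\sigma|s|^2d\mu$ is bounded on the unit ball of the graph norm in $\DD_j$. So the elements of this ball are uniformly close to $\chi(\sigma)s$ for a suitable $\chi\in C_c^\infty(\R)$. Since $D_f-D$ is bounded on tight sets, Proposition~\ref{prop:rellich} shows that the sections $\chi(\sigma)s$ form a relatively compact set.
\end{proof}

\section{The Witten genus as an index}\label{sec:index}

For admissible $f$, we denote by $\ind_j(D_f)$ the index of the Fredholm operator $D_f:\HH_j^+\to\HH_j^-$. In this section we compute it. We deform the operator near the constant loops to a linear model, and we then compare the two by excision.

\subsection{Deformations}

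The domains of our operators may change under deformation. We therefore use the following form of homotopy invariance.

\begin{lem}\label{lem:homotopy}
Let $\mathsf D_u$, $u\in[0,1]$, be odd self-adjoint operators on a graded Hilbert space. Suppose that they have a common core on which $u\mapsto\mathsf D_us$ is continuous. Suppose also that the union of the unit balls of their graph norms is relatively compact. Then the index of $\mathsf D_u$ does not depend on $u$.
\end{lem}

\begin{proof}
By the first hypothesis, the resolvents $(\mathsf D_u\pm i)^{-1}$ are strongly continuous. Taking adjoints, we see that $\Pi(\mathsf D_u+i)^{-1}$ is norm continuous for every projection $\Pi$ of finite rank. By the second hypothesis, such operators approximate $(\mathsf D_u+i)^{-1}$ in norm, uniformly in $u$. Thus the resolvents are compact and norm continuous. The index is the supertrace of the spectral projection for any bounded symmetric interval. Hence it is locally constant.
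\end{proof}

In particular, $\ind_j(D_f)$ does not depend on the admissible function $f$. Indeed, we may interpolate $f^{-\varepsilon}$ linearly, and the proof of Theorem~\ref{thm:fredholm} is uniform along this path.

\subsection{The linear model}

Let $\pi:\NN\to X$ be the Hilbert bundle of sequences $(z_k)_{k\ge1}$ in $T_\C X$ with $\sum k^{-2r}|z_k|^2<\infty$. The circle acts on $z_k$ with weight $k$. We equip $\NN$ with the Levi-Civita connection, the measure $\mathrm{vol}_X\otimes\Gamma$ and the bundle $\pi^*(S|_X)$. In this subsection $I$ runs through all indices with $|I|\ge1$. Put
\[
\nu_0=\frac1{m_0^r\psi_2(0)},\qquad
\nu_k=\frac{k^{r+1}}{m_0^r\psi_2(k/m_0)},\qquad
\alpha_k=\frac{1+k^2}{k^{2r+1}}\qquad(k\ge1).
\]
Then $\nu_k=k$ for $k\ge2m_0$. The linearizations of $K^\flat$ and $\sigma$ are
\[
K^\flat_\lin=2\sum_k\alpha_k\operatorname{Im}(\bar z_k\cdot\nabla z_k),\qquad
\sigma_\lin=K^\flat_\lin(K)=2\sum_kk\,\alpha_k|z_k|^2 .
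\]
Let $D_X$ be the horizontal Dirac operator. For $T\ge0$ we consider
\[
D^\lin_T=\nu_0D_X+Q_T+Q_T^*,\qquad
Q_T=\sum_I\nu_{|I|}\,c_I\big(\bar\partial_I+T\alpha_{|I|}z_I\big).
\]
The terms containing $T$ add up to $-iTc(K^\flat_\lin)$. This is a version of the operator of Taubes \cite{T89}, and the index computation in the next lemma is the usual one.

\begin{lem}\label{lem:model}
The operator $D^\lin_T$ is essentially self-adjoint on smooth fiberwise polynomial sections multiplied by $\exp(-T\sum\alpha_k|z_k|^2)$. On the weight space $j$ it has compact resolvent and index $\int_X\widehat A(X)\operatorname{ch}(\Theta_j)$, where $\Theta_j=0$ for $j<0$.

Given $j$, $\sigma_0>0$ and $L>0$, the following holds for large $T$. Every $s$ in the domain which has weight $j$ and vanishes on $\{\sigma_\lin<\sigma_0\}$ satisfies $\|D_T^\lin s\|\ge L\|s\|$.
\end{lem}

\begin{proof}
We write sections as multiples of $\exp(-T\sum\alpha_k|z_k|^2)$. Then $Q_T$ becomes $\sum\nu_{|I|}c_I\bar\partial_I$. Up to a constant factor, the measure becomes the Gaussian measure in which $z_I$ has variance $(1+2T\alpha_{|I|})^{-1}$. Expand in Hermite polynomials. Let $\mathsf n_k^+$ be the degree in $z_k$, and let $\mathsf n_k^-$ be the total degree in $\bar z_k$ and in the exterior variables of frequency $k$. The commutation relations give
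\[
(Q_T+Q_T^*)^2=2\sum_k\nu_k^2(1+2T\alpha_k)\,\mathsf n_k^- .
\]
For fixed values of $l_\pm=\sum k\,\mathsf n_k^\pm$ we obtain a bundle of finite rank over $X$, of weight $l_+-l_-$. On its sections, $D^\lin_T$ is the sum of a twisted Dirac operator and a parallel odd endomorphism, and these anticommute. Thus $D_T^\lin$ is a direct sum of self-adjoint elliptic operators on $X$. We have $(D_T^\lin)^2\ge c_0l_-$, with $c_0>0$ independent of $T$. This proves self-adjointness and compactness of the resolvent. The summands with $l_->0$ are invertible. The summand with $l_-=0$ and $l_+=j$ is $\nu_0$ times the Dirac operator twisted by $\Theta_j$. Its index is given by the Atiyah--Singer theorem.

For the last claim, choose $l_0$ with $c_0l_0\ge2L^2$. Let $\Pi$ be the projection to the summands of weight $j$ with $l_-\le l_0$. A section $s'$ in its range is fiberwise polynomial of degree at most $2l_0+|j|$. Hence
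\[
\int\sigma_\lin|s'|^2\le C\sum_k\frac{k\,\alpha_k}{1+2T\alpha_k}\,\|s'\|^2 ,
\]
with $C$ independent of $T$. The sum tends to $0$ as $T\to\infty$. For large $T$ and $s$ as in the statement, it follows that $\|\Pi s\|^2\le\frac12\|s\|^2$. Thus $\|D_T^\lin s\|^2\ge c_0l_0\|(1-\Pi)s\|^2\ge L^2\|s\|^2$.
\end{proof}

\subsection{Linearization near the constant loops}\label{sec:linearization}

Choose an integer $\ell\ge2m_0$ and put $\lambda=\ell+\frac12$. Then $\lambda$ is a cut near $X\subset\LL X$. We contract a small loop linearly to its mean value in Euclidean space and project back to $X$. This defines an equivariant smooth deformation of a neighborhood of $X$ to a retraction $\pi$ onto $X$. Parallel transport along the deformation identifies $B^\lambda$, $E^\lambda$ and $S^\lambda$ with the pull-backs of their restrictions to $X$. The identifications are equivariant and respect Clifford multiplication. In particular, $B^\lambda=\pi^*T_\C X$.

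For every $k\ge1$, let $z_k\in T_\C X$ be the component of $-iA^r\dot\gamma$ in $e^{ikt}B^\lambda$. At a constant loop we have $d\pi(Y)=Y_0$ and $dz_k(Y)=k^{r+1}Y_k$, where the $Y_k$ are the Fourier coefficients of $Y$. By the inverse function theorem, $(\pi,(z_k))$ is an equivariant diffeomorphism from a neighborhood of $X$ in $\LL X$ to a neighborhood of the zero section in $\NN$. We identify these neighborhoods. The two measures differ by a smooth positive factor, since both lift to Gaussian measures on $\FF^\lambda$.

The matrix $a$ vanishes on $X$, and the $B^\lambda$-component of $\dot\gamma$ vanishes there to second order. After shrinking the neighborhood, the expansion \eqref{eq:sigma}, taken over all $k\ge1$, therefore gives
\begin{equation}\label{eq:compare}
\tfrac12\sigma\le\sigma_\lin\le2\sigma .
\end{equation}

Let $\omega_\lin$ be the pull-back of the Levi-Civita connection, and put $a_\lin=0$. Let $\vartheta_\lin$ be the $E^\lambda$-valued form with components $\nu_0^{-1}d\pi$ and $\nu_k^{-1}(dz_k+\omega_\lin z_k)$ for $1\le k\le\ell$. Choose an invariant smooth function $\phi:\LL X\to[0,1]$ which equals $1$ near $X$ and is supported in a small neighborhood of $X$. For $u\in[0,1]$ put
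\[
(\vartheta_u,\omega_u,a_u,K_u^\flat)=(1-u\phi)\,(\vartheta,\omega,a,K^\flat)+u\phi\,(\vartheta_\lin,\omega_\lin,a_\lin,K^\flat_\lin).
\]
At points of $X$ we have $\vartheta=\vartheta_\lin$ and $z=0$. Hence $(\vartheta_u,\omega_u,dz)$ is an isomorphism as in \eqref{eq:parallelism} if the support of $\phi$ is small enough.

These data define a metric by \eqref{eq:coframe}, and they define vector fields $V_i,U_\zeta,W_I$. Formula \eqref{eq:d}, with blocks $k+a_u$, then defines operators $D_{u,f}$ on $\DD$. Here we keep $\mu$, $\sigma$, the connection on $S^\lambda$ and the endomorphism $h(A)$ of $E^\lambda$ fixed. We have $D_{0,f}=D_f$, and $D_{u,f}=D_f$ outside the support of $\phi$.

\begin{lem}\label{lem:uniform}
Theorem~\ref{thm:sa} and the results of Section~\ref{sec:fredholm} hold for $D_{u,f}$, uniformly in $u$, after enlarging $C_*$.
\end{lem}

\begin{proof}
Over the support of $\phi$ we work with the single cut $\lambda$. The proofs use only the following properties of the deformed data.
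\begin{enumerate}
\item[(a)] The data $\vartheta,\omega,a$ are smooth and invariant, $\omega$ is a connection, $a$ is Hermitian with $\|a\|<1$, and \eqref{eq:parallelism} is an isomorphism. This gives \eqref{eq:W}, \eqref{eq:adjoint}, and \eqref{eq:K} with regular coefficients.
\item[(b)] The form $K^\flat$ is regular and invariant, and $K^\flat(K)\ge\sigma/2$.
\item[(c)] The estimate \eqref{eq:complete} holds.
\end{enumerate}
Property (a) holds by construction, and (b) follows from \eqref{eq:compare}. The bounds on tight sets are uniform in $u$, since the data depend smoothly on $u$. As $X$ is compact, we may assume that the inverses of $(\vartheta_u,\omega_u,dz)$ are bounded over the support of $\phi$. We may assume the same for the derivatives of $a$ and of the smooth term in \eqref{eq:sigma}. Differentiating \eqref{eq:sigma} then gives $|V_i\sigma|\le C(1+\sigma)$ and $|W_I\sigma|\le C|I|^{-3}(1+\sigma)$ there. This proves (c).
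\end{proof}

\subsection{The index theorem}

\begin{thm}[Index theorem on loop space]\label{thm:main}
Let $X$ be a closed Riemannian String manifold of even dimension $n\ge6$. Then the following holds.
\begin{enumerate}
\item[(i)] For every smooth real function $f$, the Dirac operator $D_f$ is essentially self-adjoint in $L^2(\LL X,\mu;S)$ and commutes with the rotation of loops.
\item[(ii)] Admissible functions exist. For each of them, $D_f$ has compact resolvent on every weight space $\HH_j$.
\item[(iii)] For every admissible $f$ we have
\[
\sum_{j\in\Z}q^j\ind_j(D_f)=\int_X\widehat A(X)\operatorname{ch}\Big(\bigotimes_{k\ge1}\operatorname{Sym}_{q^k}(T_\C X)\Big).
\]
\end{enumerate}
\end{thm}

\begin{proof}
It remains to prove (iii). Fix $j$. Since the index does not depend on $f$, we may assume that $f$ is admissible for the whole family $D_{u,f}$ and constant near $0$. For $T\ge1$ put
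\[
D'=D_{1,Tf},\qquad D''=D^\lin_{Tf(0)},
\]
both restricted to weight $j$. By Lemmas~\ref{lem:homotopy} and~\ref{lem:uniform}, we have $\ind_j(D_f)=\ind D'$. By Lemma~\ref{lem:model}, it suffices to show that $\ind D'=\ind D''$ for large $T$.

Choose $\sigma_0>0$ so small that $f$ is constant on $[0,3\sigma_0]$, and that $\{\sigma\le3\sigma_0\}$ and $\{\sigma_\lin\le3\sigma_0\}$ lie in the interior of $\{\phi=1\}$. Over this interior we identify the two $L^2$-spaces by the square root of the ratio of the measures. On $\{\sigma\le3\sigma_0\}$, the operators $D'$ and $D''$ are built from the same vector fields and contain the same term $-iTf(0)c(K^\flat_\lin)$. They differ only through the density of the measure, the connection on $S^\lambda$ and the endomorphism $h(A)$ of $E^\lambda$. Hence $D'-D''$ is there a bounded bundle endomorphism which does not depend on $T$.

Let $\chi$ be a smooth function of $\sigma$ which equals $1$ for $\sigma\le\sigma_0$ and vanishes for $\sigma\ge2\sigma_0$. We regard it also as a function on $\NN$, extended by zero. On the direct sum of the two weight spaces, with the grading of the second one reversed, consider the odd self-adjoint operators
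\[
\mathbf D=\begin{pmatrix}D'&0\\0&-D''\end{pmatrix},\qquad
\mathbf X=\begin{pmatrix}0&\chi\\\chi&0\end{pmatrix}.
\]
Integration by parts shows that multiplication by $\chi$ maps $\DD_j$ into $\dom(D'')$, and that $D''\chi-\chi D'$ is bounded independently of $T$. By closure and duality, $\mathbf X$ preserves $\dom(\mathbf D)$. The same argument, applied to the cores, shows that multiplication by $\chi$ preserves each of the two domains. We obtain a constant $C$, independent of $T$, with
\[
\|\mathbf D\mathbf X+\mathbf X\mathbf D\|\le C,\qquad\|[\mathbf D,\chi]\|\le C .
\]

Choose $L>C$ with $\frac12(L-C)^2>CL$. On $\{\sigma\ge\sigma_0\}$, the weight in \eqref{eq:infinity} for the function $Tf$ tends to infinity uniformly as $T\to\infty$. On $\NN$, the function $1-\chi$ vanishes where $\sigma_\lin<\sigma_0/2$, by \eqref{eq:compare}. So Lemma~\ref{lem:model} applies there. For large $T$ and all $s\in\dom(\mathbf D)$ we conclude that
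\[
L\|(1-\chi)s\|\le\|\mathbf D(1-\chi)s\|\le\|\mathbf Ds\|+C\|s\| .
\]
Since $\|\chi s\|=\|\mathbf Xs\|$, this gives $(L-C)\|s\|\le\|\mathbf Ds\|+L\|\mathbf Xs\|$. Therefore
\[
\|(\mathbf D+L\mathbf X)s\|^2\ge\|\mathbf Ds\|^2+L^2\|\mathbf Xs\|^2-CL\|s\|^2\ge\big(\tfrac12(L-C)^2-CL\big)\|s\|^2 .
\]
Thus $\mathbf D+L\mathbf X$ is invertible. The operator $\mathbf D$ has compact resolvent, so a bounded odd perturbation does not change its index. Hence $\ind D'-\ind D''=\ind\mathbf D=0$.
\end{proof}

\appendix
\section{Equivariant spinor bundles}\label{app:spinors}

The existence of a spinor bundle on the loop space of a String manifold is well known \cite{M92,KW20,L23}. In this appendix we derive the equivariant version stated in Proposition~\ref{prop:spinors}. We use two standard facts.

The first concerns the Fock representation \cite[Ch.~6 and 12]{PS86}. Let $\Delta_n$ be the graded spinor module. Then $\Delta_n\,\widehat\otimes\bigwedge(\bigoplus_{k>0}e^{ikt}\C^n)$ is an irreducible graded module for the Clifford algebra of $L^2(S^1,\R^n)$. The group $H^1(S^1,\Spin_n)\rtimes S^1$ acts on it projectively by even unitaries, compatibly with Clifford multiplication. Let $N$ be an isotropic subspace whose projection differs from the projection to positive frequencies by a Hilbert--Schmidt operator. Then the module is the tensor product of $\bigwedge N$ with the finite dimensional subspace annihilated by $\overline N$. This subspace depends continuously on $N$ in the Hilbert--Schmidt topology.

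The second fact is due to Atiyah and Segal \cite[Sect.~6]{AS04}. An $S^1$-equivariant projective Hilbert bundle is the projectivization of an equivariant Hilbert bundle if its class in $H^3_{S^1}(\,\cdot\,;\Z)$ vanishes. Here the base is assumed to be locally equivariantly contractible, and the bundle locally equivariantly trivial, with respect to the stabilizers. On a loop space these conditions follow by using short geodesics and parallel transport along them.

\begin{proof}[Proof of Proposition~\ref{prop:spinors}]
The homotopy fiber of $\frac12p_1:B\Spin_n\to K(\Z,4)$ is $4$-connected and of finite type. Thickening a finite skeleton, we find a $4$-connected manifold $X'$, a Spin vector bundle $V\to X'$ and a smooth map $X\to X'$ which pulls $V$ back to $TX$ as a Spin bundle. The Fock representation defines an equivariant projective bundle over $\LL X'$. This space is $3$-connected, so $H^3_{S^1}(\LL X';\Z)=H^3(BS^1;\Z)=0$. Hence the projective bundle lifts to an equivariant Hilbert bundle, which inherits the grading and the Clifford multiplication.

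Over the constant loops in $X'$, the lift differs from the standard Fock bundle of $V$ by an equivariant line bundle. Since $H^2(X';\Z)=0$, this line bundle is given by a character of the circle. We remove the character and pull back to $\LL X$. The resulting bundle $S$ satisfies (iii).

In an $H^1$-Spin frame along $\gamma$, the space $N^\lambda$ is the image of $\bigoplus_{k>\ell}e^{ikt}\C^n$ under the unitary $H^1$-loop $(v_1,\dots,v_n)$. It therefore satisfies the Hilbert--Schmidt condition, continuously in $\gamma$. This gives (i).

It remains to prove (ii). The bundle $E^\lambda$ has even rank and is oriented by the grading of $S^\lambda$. Its second Stiefel--Whitney class vanishes on each orbit, hence on an invariant neighborhood of the orbit. Choose a Spin structure there. The double cover of the circle acts on its spinor bundle. We twist this action by a character so that the isotropy representation at one point agrees with that of $S^\lambda$. We obtain a smooth equivariant Clifford module. By Lemma~\ref{lem:connection}, the connection induced by $\nabla$ has the properties required in (ii). The module is equivariantly isomorphic to $S^\lambda$ over the orbit. We extend the isomorphism, average it and normalize it. In this way we get an invariant open cover of $\LL X$, smooth modules $S_i$ with connection, and continuous equivariant unitary isomorphisms $\Phi_i:S_i\to S^{\lambda_i}$.

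On an overlap we pass to the larger cut, by tensoring with the exterior algebra of $N^{\lambda_i}\ominus N^{\lambda_j}$ if $\lambda_i<\lambda_j$. Then $\Phi_j^{-1}\Phi_i$ is a continuous invariant unit section of a smooth line bundle with invariant connection. Averaging over the circle preserves smoothness of sections of this bundle, since the covariant derivatives of the rotated sections are locally bounded, uniformly in the angle. By averaging a smooth approximation, we can write $\Phi_j^{-1}\Phi_i$ near any orbit as $e^{if_{ij}}$ times a smooth invariant unit section. Here $f_{ij}$ is real, continuous and invariant.

The $f_{ij}$ define a \v Cech cocycle on the orbit space, with values in the sheaf of invariant continuous functions modulo smooth ones. This sheaf is fine. After refining the cover and multiplying the $\Phi_i$ by invariant continuous phases, all transition maps are therefore smooth. This defines compatible smooth structures on the $S^\lambda$. The local connections differ by scalar one-forms. We patch them with an invariant partition of unity, which preserves the properties in (ii).
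\end{proof}

\begin{thebibliography}{99}

\bibitem{AS04} M.~Atiyah and G.~Segal, \emph{Twisted $K$-theory.} Ukr. Math. Bull. \textbf{1} (2004), 291--334.

\bibitem{B16} C.~Becker, \emph{Cheeger-Chern-Simons theory and differential String classes.} Ann. Henri Poincar\'e \textbf{17} (2016), 1529--1594.

\bibitem{B02} M.~Braverman, \emph{Index theorem for equivariant Dirac operators on noncompact manifolds.} $K$-Theory \textbf{27} (2002), 61--101.

\bibitem{CMM97} A.~Carey, J.~Mickelsson and M.~Murray, \emph{Index theory, gerbes, and Hamiltonian quantization.} Comm. Math. Phys. \textbf{183} (1997), 707--722.

\bibitem{D92} B.~Driver, \emph{A Cameron-Martin type quasi-invariance theorem for Brownian motion on a compact Riemannian manifold.} J. Funct. Anal. \textbf{110} (1992), 272--376.

\bibitem{GL83} M.~Gromov and H.~B.~Lawson, \emph{Positive scalar curvature and the Dirac operator on complete Riemannian manifolds.} Publ. Math. IH\'ES \textbf{58} (1983), 83--196.

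\bibitem{JLW87} A.~Jaffe, A.~Lesniewski and J.~Weitsman, \emph{Index of a family of Dirac operators on loop space.} Comm. Math. Phys. \textbf{112} (1987), 75--88.

\bibitem{JL97} J.~D.~S.~Jones and R.~L\'eandre, \emph{A stochastic approach to the Dirac operator over the free loop space.} Tr. Mat. Inst. Steklova \textbf{217} (1997), 258--287.

\bibitem{K87} T.~Killingback, \emph{World-sheet anomalies and loop geometry.} Nuclear Phys. B \textbf{288} (1987), 578--588.

\bibitem{K73} J.~J.~Kohn, \emph{Pseudo-differential operators and hypoellipticity.} Proc. Sympos. Pure Math. \textbf{23} (1973), 61--69.

\bibitem{KM13} C.~Kottke and R.~Melrose, \emph{Equivalence of string and fusion loop-spin structures.} arXiv:1309.0210.

\bibitem{KW20} P.~Kristel and K.~Waldorf, \emph{Connes fusion of spinors on loop space.} arXiv:2012.08142.

\bibitem{L01} G.~Landweber, \emph{Multiplets of representations and Kostant's Dirac operator for equal rank loop groups.} Duke Math. J. \textbf{110} (2001), 121--160.

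\bibitem{L23} M.~Ludewig, \emph{The spinor bundle on loop space.} arXiv:2305.12521.

\bibitem{M92} D.~McLaughlin, \emph{Orientation and string structures on loop space.} Pacific J. Math. \textbf{155} (1992), 143--156.

\bibitem{M20} R.~Melrose, \emph{An analytic Dirac-Ramond operator.} Expanded notes of a colloquium at the Simons Center, Stony Brook, 2020.

\bibitem{PS86} A.~Pressley and G.~Segal, \emph{Loop groups.} Oxford University Press, 1986.

\bibitem{SW03} M.~Spera and T.~Wurzbacher, \emph{The Dirac-Ramond operator on loops in flat space.} J. Funct. Anal. \textbf{197} (2003), 110--139.

\bibitem{S08} A.~Stacey, \emph{How to construct a Dirac operator in infinite dimensions.} arXiv:0809.3104.

\bibitem{S96} S.~Stolz, \emph{A conjecture concerning positive Ricci curvature and the Witten genus.} Math. Ann. \textbf{304} (1996), 785--800.

\bibitem{T22} D.~Takata, \emph{An index theorem for loop spaces.} arXiv:2208.12129.

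\bibitem{T89} C.~H.~Taubes, \emph{$S^1$ actions and elliptic genera.} Comm. Math. Phys. \textbf{122} (1989), 455--526.

\bibitem{W88} E.~Witten, \emph{The index of the Dirac operator in loop space.} In: Elliptic curves and modular forms in algebraic topology, Lecture Notes in Math. \textbf{1326}, Springer, 1988, 161--181.

\end{thebibliography}

\end{document}
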